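\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fu}{\mathfrak{u}(3)}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sgn}{sgn}

\title{Slice and ribbon pretzels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify ribbon pretzel knots up to isotopy. We also prove the slice-ribbon conjecture for pretzel knots, except for some mutants in two explicit families of non-fibered odd knots with a parameter $\pm1$. In particular it holds for all fibered pretzel knots, all even ones, and all those without a parameter $\pm1$. The order of the parameters is detected by flat $U(3)$ connections on an orbifold, by twisted Alexander polynomials, and by Donaldson's theorem in a dihedral cover.
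\end{abstract}

\maketitle

\section{Introduction}

A knot is \emph{slice} if it bounds a smooth disk in $B^4$, and \emph{ribbon} if the disk can be chosen without local maxima. Between the two lies a condition of Casson and Gordon \cite{CG1}: a slice disk is \emph{homotopically ribbon} if the knot group surjects onto the group of its complement. The slice-ribbon conjecture predicts equality throughout in
$$
\{\text{ribbon}\}\subseteq\{\text{homotopically ribbon}\}\subseteq\{\text{slice}\}.
$$

Pretzel knots are a standard test for the conjecture. Lecuona and Wand \cite[Theorem~1.1]{LW} determined which prime pretzel knots are both fibered and ribbon, with two limitations: an ``exceptional'' family was left out, and the answer was given up to reordering of the parameters. Saurabh \cite{Sa} has since removed the first limitation. The second is built into the method, since reordering is a mutation and does not change the double branched cover. In this article we remove it, together with the hypothesis of fiberedness. In all but two families we also weaken ``ribbon'' to ``slice''.

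We need a few conventions. Parameters are non-zero, since a zero produces a sum of 2-bridge knots, for which see \cite{Li2}. Parameters $\pm1$ are called \emph{unitary}, and $[1^d]$ stands for $d$ copies of $1$. After an isotopy we may, and always do, assume that a list of parameters contains neither both $1$ and $-1$, nor both $\pm1$ and $\mp2$. Write the non-unitary parameters of $K$ in order around a circle. We say that $K$ \emph{reduces} to each knot obtained by repeatedly (or never) deleting two neighbours $q,-q$.

\begin{thm}\label{t:main}
A pretzel knot $K$ is ribbon if and only if it is homotopically ribbon, and if and only if it reduces, up to mirror image, to one of the following:
\begin{enumerate}
\item $P(k)$, with $k\geq1$;
\item $P(p,-p-1)$, with $p\geq2$;
\item $P(1,3,p,-p-3)$, with $p\geq1$;
\item $P([1^4],p,-p-1)$, with $p\geq2$;
\item $P([1^{k\pm2}],k)$, with $k\geq2$ even;
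\item $P(1,-3,-6)$;
\item $P(1,p,-p-4)$, with $p\geq1$ odd;
\item $P([1^4],-3,-3,-3)$.
\end{enumerate}
Moreover, if $K$ is slice then it is ribbon, except perhaps when its parameters are, up to order and overall sign, those of \emph{(7)} with $p\geq3$ or those of \emph{(8)}, together with at least one pair $q,-q$.
\end{thm}

Each of the eight lists has at most three non-unitary entries, so its order is immaterial. No knot in the two undecided families is fibered, and the classification of \cite{LW} becomes the following.

\begin{cor}\label{c:fibered}
A fibered pretzel knot is slice if and only if it is ribbon. Up to mirror image, a non-trivial pretzel knot $K$ is fibered and slice exactly when one of the following holds:
\begin{enumerate}
\item[(a)] $K=P([1^4],-3,-3,-3)$;
\item[(b)] $K=P(k,q_1,\dots,q_{2r})$ reduces to $P(k)$ with $k\geq2$ even, and either the signs of $q_1,\dots,q_{2r}$ alternate, or $k=2$ and exactly one pair of neighbours in the cyclic sequence $(-2,q_1,\dots,q_{2r})$ have the same sign;
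\item[(c)] $K$ reduces to $P(1,3,p,-p-3)$ with $p\geq1$;
\item[(d)] $K$ reduces to $P(p,-p-1)$ with $p\geq2$, the signs of its parameters alternate, and $p$ is the unique parameter of least absolute value.
\end{enumerate}
\end{cor}

For example, $P(1,2,7,3,-5,-7)$ is fibered and has a ribbon mutant, but it is not slice. For knots without unitary parameters, Theorem~\ref{t:main} proves Lecuona's Conjecture~2.4 in \cite{Le} and Bryant's ``Pretzel Slice-Ribbon Conjecture'' \cite{Br}, as amended in \cite{LW}. It falls short of the slice-ribbon conjecture for all pretzel knots: we show that $P(1,3,5,-7,-5)$, for instance, is not ribbon, but our argument does not show that it is not slice.

The strategy is the following. The lattice embedding given by a slice disk matches some of the parameters in pairs $q,-q$, which we call \emph{chords}. The remaining parameters, the \emph{core}, turn out to form one of the lists (1)--(8). We then prove that two chords never cross, and that a chord never has non-unitary parameters of the core on both of its sides. Only this last step, for the cores (7) and (8), needs the disk to be homotopically ribbon.

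Section~\ref{s:background} recalls known results, Section~\ref{s:tools} sets up the obstructions, and Section~\ref{s:proofs} contains the proofs.

\section{Pretzel knots: sliceness and fiberedness}\label{s:background}

The link $P(p_1,\dots,p_n)$ consists of $n$ cyclically arranged vertical \emph{columns} with $p_i$ half twists, neighbouring columns being joined by a top arc and a bottom arc. A pretzel knot has Type~1 if all its parameters are odd. Otherwise exactly one is even, and the knot has Type~2 if $n$ is odd and Type~3 if $n$ is even. Flypes move a unitary column to any position. In Type~1 all top and bottom arcs run in the same direction. In Types~2 and~3 the strands of each column are parallel, apart from the even column in Type~2, and the parallel columns point alternately down and up.

All the disks we need are already in the literature.

\begin{prop}\label{p:disks}
A pretzel knot which reduces to one of \emph{(1)--(8)} is ribbon.
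\end{prop}
\begin{proof}
A band move deletes two neighbours $q,-q$ and splits off an unknot \cite[Proposition~2.1]{Le}, so it is enough to consider the lists themselves. The knots (1) and (2) are trivial. Disks for (3) and (8) are drawn in \cite[Section~4]{LW}. The knots (4)--(7) are 2-bridge, with fractions
$$
\frac{(2p+1)^2}{4p+1},\qquad\frac{(k\pm1)^2}{k},\qquad\frac95,\qquad\frac{(p+2)^2}{p+1}.
$$
These have the form $m^2/(mj\pm1)$ with $\gcd(m,j)=1$, so the knots are ribbon \cite{Li1}.
\end{proof}

The obstructions begin with Lisca's work on 2-bridge knots \cite{Li1}. Greene and Jabuka \cite{GJ} settled three strands in Type~1, and Bryant \cite{Br} settled five non-unitary strands up to mutation. Lecuona \cite[Theorem~1.1]{Le} treated Types~2 and~3 without unitary parameters, up to mutation and outside the exceptional family. That family was narrowed in \cite{KLS} and eliminated in \cite[Corollary~1.3]{Sa}. We use the following part of their result.

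\begin{thm}[Lecuona, Kim--Lee--Song, Saurabh]\label{t:LS}
The odd parameters of a slice Type~2 pretzel knot without unitary parameters can be arranged in pairs $q,-q$.
\end{thm}

Concerning the order, Herald, Kirk and Livingston \cite{HKL} showed that $P(3,5,-3,-5,7)$ is not slice, and Miller \cite{Mi} did the same for infinitely many mutants with four strands. Both used twisted Alexander polynomials. Aceto, Kim, Park and Ray \cite{AKPR} detected the order in 4-stranded pretzel links by passing to covers.

Finally, we record the cases of Gabai's classification that we need; see also \cite[Sections~2 and~4]{LW}.

\begin{thm}[{Gabai \cite[Theorem~6.7]{Ga}}]\label{t:Gabai}
Let $K$ be a non-trivial pretzel knot.
\begin{itemize}
\item In Type~1, $K$ fibers if and only if it is $\pm P([1^d],-3,\dots,-3)$ with $d\geq1$.
\item In Type~2, let $k$ be the even parameter and $s$ the sum of the signs of the odd ones. If $s\neq0$, then $K$ fibers if and only if $|s|=|k|=2$. If $s=0$, it fibers if and only if it has no unitary parameter and replacing each odd parameter $q$ by $-2\sgn q$ gives a cyclic sequence $\pm(2,-2,\dots,2,-2,m)$ with $m\in\Z$.
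\item In Type~3, let $s$ be the sum of the signs of all parameters. If $s\neq0$, then $K$ fibers if and only if $|s|=2$. If $s=0$ and there is no unitary parameter, it fibers if and only if the signs alternate and a unique parameter has least absolute value.
\end{itemize}
\end{thm}

\section{Pretzel knots, lattices and flat connections}\label{s:tools}

From now on $K$ is a pretzel knot with a slice disk $D$. Let $Y$ and $W$ be the double covers of $S^3$ and $B^4$ branched over $K$ and $D$. Then $Y$ is Seifert fibered and $W$ is a $\Z/2$-homology ball.

\subsection{Negative graphs and Donaldson's obstruction.}
After mirroring, the sum $e$ of the reciprocals of the parameters is positive. Let $d$ be the sum of the unitary parameters, $t$ the number of parameters greater than $1$, and $-n_1,\dots,-n_r$ the parameters less than $-1$. Then $Y$ bounds a negative definite star-shaped plumbing $X$ \cite[Section~3.1]{LW}. Its central vertex $v_c$ has weight $-d-t$. Its \emph{legs} are a vertex $v_j$ of weight $-n_j$ for each $j$, and a chain $u_1,\dots,u_{p-1}$ of weight $-2$ for each parameter $p>1$, attached at $u_1$.

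Apply Donaldson's theorem \cite{Do} to $C=X\cup-W$, and change the sign of the form. The lattice $\Lambda=H_2(X)$ becomes a sublattice of odd index in the standard $\Z^N$.

The vertices are independent modulo $2$. So the chain vertices, viewed as edges joining two coordinates, form a forest. Two of them therefore share a coordinate exactly when they are adjacent in the plumbing, and no three do. It follows that, up to signs, the chain of $p$ is $u_k=\mathbf e_k-\mathbf e_{k+1}$ on a set of $p$ coordinates, its \emph{block}, and that different chains have disjoint blocks. We count each remaining coordinate as a block of size $1$. Comparing ranks, there are $r+1$ blocks. Denote their sizes by $p_0,\dots,p_r$.

Orient the spheres so that $v_c\cdot u_1=v_c\cdot v_j=1$. On the $i$th block, $v_j$ has a constant value $a_{ji}$, and $v_c$ has the form $(\lambda+1,\lambda,\dots,\lambda)$, with sum $\gamma_i$ say. Write $a_j=(a_{ji})_i$ and $\gamma=(\gamma_i)_i$. Computing products gives
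\begin{equation}\label{e:blocks}
\gamma_i\equiv1\ (\mathrm{mod}\ p_i),\qquad \sum_i\gamma_ia_{ji}=1,\qquad \sum_ip_ia_{ji}a_{ki}=n_j\delta_{jk},\qquad d=\sum_i\frac{\gamma_i^2}{p_i}-\sum_{p_i>1}\frac1{p_i}.
\end{equation}
If $n_j=2$, then $a_j$ is supported on blocks of size $1$, and one of these has $\gamma_i\ne0$. Then $d>0$, contrary to our conventions. Hence every $n_j\geq3$.

Suppose $a_j$ is supported on a single block $i$. Then $a_{ji}=\gamma_i=1$, the number $q=p_i=n_j$ is odd, and all other $a_k$ vanish on this block. We call the two columns $q,-q$ a \emph{chord}. The parameters in no chord form the \emph{core}. A chord divides the other columns into two \emph{sides}. It \emph{crosses} a chord with one column on each side, and it \emph{splits the core} if both sides contain non-unitary parameters of the core.

The kernel of $H_1(Y)=\Lambda^*/\Lambda\to H_1(W)$ is $\Z^N/\Lambda$. In the block of a chord,
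$$
q\,\mathbf e_1=v_j+\sum_k(q-k)u_k .
$$
So $x\mapsto\exp(2\pi i\,x\cdot\mathbf e_1)$ is a character of $H_1(Y)$ of order $q$ which extends over $W$. It is trivial on the meridians of $v_c$ and of the other legs, and takes inverse values on those of $v_j$ and $u_1$. This is the \emph{character of the chord}.

\subsection{Signature and correction terms.}
The Wu set is the set of vertices whose sum is characteristic in $\Lambda$, hence in $\Z^N$. Since $K$ has signature zero, this sum has norm $N$ by Saveliev's formula \cite{Sav}, so its entries are $\pm1$; compare \cite[Section~3.3]{LW}. No two vertices of the Wu set are adjacent, so the same is true of their sum with any signs. Therefore:
\begin{itemize}
\item[(W)] The vertices of the Wu set have entries $0,\pm1$, and their supports partition the coordinates.
\end{itemize}

The next condition is due to Greene and Jabuka \cite{GJ} and is called cubiquity in \cite{GO}. A characteristic vector of $\Z^N$ gives a spin$^c$ structure on $Y$ which extends over $W$, and so has correction term zero. As $X$ has at most one bad vertex, \cite[Corollary~1.5]{OS} shows that the vector is congruent modulo $2\Lambda$ to one of norm $N$. Equivalently, every coset of $\Lambda$ meets $\{0,1\}^N$. Now sum over blocks, and let $\Lambda'\subset\Z^{r+1}$ be spanned by $\gamma$ and the vectors $(p_ia_{ji})_i$. We obtain:
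\begin{itemize}
\item[(C)] Every coset of $\Lambda'$ meets the box $\prod_i[0,p_i]$. Consequently every coset of $2\Lambda'$ contains a vector $\xi$ with $|\xi_i|\leq p_i+1$ for all $i$.
\end{itemize}
For the second statement and the coset of $\omega$, apply the first to $(\lfloor(\omega_i+p_i)/2\rfloor)_i$. Both \eqref{e:blocks} and (C) persist when we delete the block and the vector of a chord.

\subsection{The knot group.}\label{ss:group}
In this subsection $p_1,\dots,p_n$ are all the parameters, in order. Let $\mu_i$ be the meridian of the top arc to the right of column $i$, with $\mu_0=\mu_n$. Let $b_i=\mu_i^{\pm1}$ according as that arc runs to the right or to the left, and put $z_i=b_{i-1}b_i^{-1}$. The knot group is generated by the $\mu_i$ and a loop $h$ around a top and a bottom arc, with one relation $h=W_i$ for each column:
\begin{equation}\label{e:pres}
W_i=z_i^mb_{i-1}z_i^{-m}b_i\quad(p_i=2m+1),\qquad W_i=z_i^mb_{i-1}^{-1}z_i^{-m}b_{i-1}\quad(p_i=2m).
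\end{equation}
Conjugation by $z_i^{\lfloor p_i/2\rfloor}$ and by $z_i^{\lceil p_i/2\rceil}$ carries the meridians at the top left and top right of the column to the lower ends of their strands. The longitude is the product along $K$ of these elements or their inverses, times a power of the meridian. Modulo squares of meridians the relations read $h=z_i^{p_i}$, and the words of even length form $\pi_1(Y)$, with $h$ the regular fiber.

Now suppose that two chords cross, their parameters being $p,q,-p,-q$ in this order. If there is an even column, we start counting just after it. Kill the $\mu_i^2$, the element $h$, and the $z_i$ of all other columns. The quotient $\widehat\Gamma$ is generated by involutions $r_0,r_1,r_2,r_3$, with $r_4=r_0$. Its even subgroup $\Gamma$ is the orbifold group of a sphere with four cone points of odd order. Let $x_i$ be the square root of $r_{i-1}r_i$ in the cyclic group it generates, and put
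$$
c_i=x_1\cdots x_i,\qquad w_i=c_ic_{i-1}^{-1},\qquad c=c_4 .
$$
Then $r_i=c_i^{-1}r_0c_i$, so $c$ commutes with $r_0$. The $w_i$ generate $\Gamma$, are conjugate to the $x_i$, and are inverted by $r_0$. Hence
\begin{equation}\label{e:c}
w_4w_3w_2w_1=c,\qquad w_1w_2w_3w_4=c^{-1}.
\end{equation}
The characters $\alpha,\beta$ of the two chords take the values $(a,1,a^{-1},1)$ and $(1,b,1,b^{-1})$ on the $w_i$, where $a,b\neq1$ have odd order.

\subsection{Flat connections.}
We keep the two crossing chords. Collapsing their four legs in $C$ gives a closed orbifold $Z$ with $b_1=b^+=0$ and four cone points. Let $Z^*$ be its smooth part and $\pi=\pi_1(Z^*)$. The complement of the four legs in $X$ has fundamental group $\Gamma$, so there is a map $\Gamma\to\pi$. The group $H_1(\pi)$ has odd order, and $\alpha,\beta$ extend to $\pi$.

We show that many other representations of $\Gamma$ extend too. The method of counting reducible connections on an orbifold is that of Fintushel and Stern \cite{FS}; it was applied to flat reducibles by Mati\'c \cite{Ma} and Ruberman \cite{Ru}. Part (b) below is in the spirit of vanishing by cosections \cite{KP}.

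Let $\rho_0=\chi_1\oplus\chi_2\oplus\chi_3$, where the $\chi_i$ are distinct characters in the group generated by $\alpha,\beta$. The diagonal torus $T\subset U(3)$ acts on $\fu$; write $\C_{ij}$ for the $(i,j)$ entry. Let $2m_{ij}$ be the number of $w_k$ on which $\chi_i\neq\chi_j$, and put
$$
V=\bigoplus_{i<j}\C_{ij}^{\,m_{ij}} .
$$
We give a representation near $\rho_0$ the coordinates $u\in\fu^4$ defined by $\rho(w_k)=\exp(u_k)\rho_0(w_k)$. Recall that a limit of directions $u/|u|$ of representations tending to $\rho_0$ is a cocycle whose cup square vanishes in cohomology.

\begin{prop}\label{p:flat}
Let $\mathcal R$ be a closed set of representations $\Gamma\to U(3)$ containing all those which extend to $\pi$. Let $f\colon\fu^4\to V$ be linear and $T$-equivariant, and suppose $\rho_0$ is an isolated zero of $f$ on $\mathcal R$. Let $\mathcal R_y$ be the set of $\rho\in\mathcal R$ near $\rho_0$ with $f(\rho)=y$. For all small $y\in V$:
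\begin{enumerate}
\item[(a)] $\mathcal R_y$ is not empty.
\item[(b)] If $L\in\Z[\Gamma]$ maps to the equivariant self-intersection of a class $S\in\pi_2(Z^*)$, there is no continuous $\xi\colon\mathcal R_y\to\fu$ with $\langle\mathrm{Ad}\rho(L)\,\xi(\rho),\xi(\rho)\rangle>0$ for all $\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider all orbifold $U(3)$ bundles on $Z$ which carry a flat connection. Their Sobolev connections, modulo gauge transformations trivial at a base point, form a Hilbert manifold with a $T$-action, on which $A\mapsto F_A^+$ is a Fredholm section \cite{DK,FS}. By Chern--Weil theory $\|F_A^-\|=\|F_A^+\|$. So the zero set is the compact space $\mathrm{Hom}(\pi,U(3))$.

Restrict to connections whose holonomies along four loops representing the $w_k$ are near $\rho_0$, and consider the section $\Psi=(F^+,f)$. Its zeros are the extensions of $\rho_0$ to $\pi$, and form a compact set. The zeros fixed by $G=\{\pm1\}^3\subset T$ are the diagonal extensions. There are $|\mathrm{coker}(H_1\Gamma\to H_1\pi)|^3$ of these, an odd number.

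Linearize at a fixed zero. The diagonal part is invertible, since $b_1=b^+=0$. The $(i,j)$ part is twisted by a character $\psi$ which is non-trivial at $2m_{ij}$ cone points. The twisted Euler characteristic is $\chi(Z)-2m_{ij}$. The twisted signature is $\sigma(Z)$, because the two cone points of a chord, with their characters, are mirror images and their defects cancel. As $\chi(Z)+\sigma(Z)=2$, we get
$$
\dim H^1(Z;\psi)-\dim H^+(Z;\psi)=m_{ij}-1 .
$$
The framing at the base point adds $1$. So $F^+$ has equivariant index $V$, and $\Psi$ has equivariant index zero.

Thus $\Psi$ has a degree modulo $2$, and we claim that it is $1$. Add a finite-dimensional $G$-representation $O$ mapping equivariantly onto the cokernels along the zero set. This replaces $\Psi$ by an equivariant map $M\to O$ from a finite-dimensional $G$-manifold, with the same zeros. Each fixed zero $x$ is regular for $M^G\to O^G$, and $T_xM\cong O$ as representations. By the localization theorem in $H_G^*(\,\cdot\,;\Z/2)$ \cite{AP}, the degree is the sum over these $x$ of the ratio of the Euler classes of $O/O^G$ and $T_xM/T_xM^G$. Each ratio is $1$, which proves the claim. For small $y$ the section $(F^+,f-y)$ has the same degree, and (a) follows.

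Suppose $\xi$ is as in (b). Represent $S$ by an immersed sphere, with normal disk bundle $U$. At a zero $A$ of $(F^+,f-y)$, the vector $\xi$ extends to a parallel section over $U$. Multiply it by a Thom form and push forward. This gives a closed adjoint-valued 2-form $\omega_A$, continuous in $A$, with $\omega_A\cdot\omega_A>0$. Choose a smooth section $\nu$, locally of finite rank, with $\|\nu_A-\omega_A^+\|^2<\omega_A\cdot\omega_A$ at every such zero.

Since the degree is $1$, the equations $F^+=\varepsilon\nu$, $f=y$ have solutions $A_\varepsilon$ converging to a flat $A$ along a sequence $\varepsilon\to0$. As $\|F^-\|=\|F^+\|$, a subsequence of $F_{A_\varepsilon}/\varepsilon$ converges weakly in $L^2$ to a form $\phi$. It satisfies $\phi^+=\nu_A$ and $\phi\cdot\phi\geq0$, and it is closed by the Bianchi identity.

Over the simply connected $U$ the connection $A$ is trivial. In Coulomb gauge there, $A_\varepsilon=d+a_\varepsilon$ with $\|a_\varepsilon\|_{L^2_1}=O(\varepsilon)$, because $H^1(U)=0$. So $F_{A_\varepsilon}=da_\varepsilon+O(\varepsilon^2)$, the form $\phi$ is exact on $U$, and $\phi\cdot\omega_A=0$. We reach the contradiction
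$$
\omega_A\cdot\omega_A\leq(\phi-\omega_A)\cdot(\phi-\omega_A)\leq\|\nu_A-\omega_A^+\|^2 .
$$
\end{proof}

\section{Proofs}\label{s:proofs}

We first determine the core, then show that chords do not cross, and finally that they do not split the core. At each step Type~1 is treated separately from Types~2 and~3.

\subsection{The core.}

\begin{prop}\label{p:core1}
In Type~1 the core is \emph{(1)}, \emph{(7)} or \emph{(8)}. In case \emph{(7)} its vector is $a_1=(2,-1)$, on blocks of sizes $1,p$. In case \emph{(8)} its four blocks have size $1$, and $a_1+a_2+a_3$ is divisible by $3$.
\end{prop}
\begin{proof}
The Wu set consists of $v_c$ and the vertices $u_2,u_4,\dots,u_{p-1}$ of each chain. By (W) we may take $\gamma=(1,\dots,1)$. Delete the chords. If now $r=0$ the core is (1), so assume $r\geq1$.

Each $a_j$ has coordinate sum $1$ and is not a coordinate vector, so $|a_j|^2=\sum_ia_{ji}^2$ is odd and at least $3$. No $k\geq1$ of the $a_j$ are supported on only $k$ blocks. Otherwise they would be an orthogonal basis there for the form $\sum p_ix_i^2$, and Parseval's identity for the coordinate vectors and for $(1/p_i)_i$ would give
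$$
\sum_j|a_j|^2/n_j=\sum_i1/p_i=\sum_j1/n_j .
$$
In particular $w_i:=\sum_ja_{ji}^2\geq1$ for every $i$. Put $E=\sum_j(|a_j|^2-3)$. By linear independence we can number the blocks so that $a_{jj}\neq0$, and then $n_j\geq p_j$ for $j\geq1$.

We apply (C) to the cosets of two sums of basis vectors; a similar test appears in \cite{GO}. We find an integer $c$ of either prescribed parity, and odd integers $m_j$, such that $y=\sum m_ja_j$ and $\xi_i=p_iy_i-c$ satisfy $|\xi_i|\leq p_i+1$. Note that $y_i\equiv w_i$ modulo $2$. By \eqref{e:blocks},
$$
\sum_i(p_iy_i^2-2cy_i)=\sum_j(n_jm_j^2-2cm_j).
$$
Let $\varphi(p)$ be the minimum of $pm^2-2cm$ over odd $m$, and put $\lambda_i=p_iy_i^2-2cy_i-\varphi(p_i)$. We have $\varphi(n_j)\geq\varphi(p_j)+n_j-p_j$ and $\varphi(p_0)\leq p_0-2|c|$. Therefore
\begin{equation}\label{e:ineq}
\sum_i\lambda_i\ \geq\ \sum_jn_j-\sum_ip_i+2|c|\ =\ \sum_i(p_i-1)(w_i-1)+2r-1+E+2|c| .
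\end{equation}
On the other hand $p_i\lambda_i=\xi_i^2-\min_{m\text{ odd}}(p_im-c)^2$. If $w_i$ is odd, this gives $\lambda_i\leq4$ for odd $c$ and $\lambda_i=0$ for even $c$. If $w_i$ is even, it gives $\lambda_i=2|\xi_i|-p_i$, and $|\xi_i|\leq p_i$ for odd $c$.

Add \eqref{e:ineq} for an odd $c$ and an even $c'$. For even $w_i$ put $\delta_i=2p_i+1-|\xi_i|-|\xi_i'|\geq0$. The result is
$$
E+|c|+|c'|+\sum_{w_i\text{ odd}}(p_i-1)(w_i-1)+\sum_{w_i\text{ even}}\big((p_i-1)(w_i-2)+\delta_i\big)\leq3 .
$$
Suppose $p_i\geq3$ and $w_i$ is even. If $c'=0$, then $y'_i=0$ and $\delta_i\geq4$. Otherwise $|c|=1$ and $|c'|=2$, so $y_i=0$ and $\delta_i>0$. Both are impossible. We conclude that $w_i=1$ whenever $p_i\geq3$, and that $E\leq2$. So the $a_j$ are orthogonal for the standard form on $\Z^{r+1}$, and all have norm $3$ except possibly one of norm $5$.

Two orthogonal vectors of norm $3$ whose supports meet share exactly two coordinates. Their orthogonal complement in the four coordinates they use is $\langle3\rangle\oplus\langle3\rangle$. Hence the vectors of norm $3$ fall into clusters with disjoint supports: one vector on three coordinates, or two or three vectors on four. The respective complements are $A_2$, $\langle3\rangle\oplus\langle3\rangle$ and $\langle3\rangle$. The complement of all the clusters is the sum of these lattices and of a copy of $\Z$ for each unused coordinate.

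If there is a vector of norm $5$, this complement has rank $2$ and represents $5$. It must then be $\Z^2$, so $r=1$ and we have (7). Otherwise it has rank $1$, so $r=3$ and there is a single cluster. It uses each coordinate at least twice, so all blocks have size $1$ and we have (8). Comparing norms, $\gamma-\frac13(a_1+a_2+a_3)$ is a generator of the complement $\langle3\rangle$, and so is integral.
\end{proof}

\begin{prop}\label{p:core23}
In Types~2 and~3 the core is one of \emph{(1)--(6)}.
\end{prop}
\begin{proof}
We allow ourselves to change the sign of a block. This only weakens the congruence in \eqref{e:blocks} to $\gamma_i\equiv\pm1$, and does not affect (C).

\emph{Type 3.} The Wu set is $\{v_1,\dots,v_r\}$, so by (W) the $r+1$ blocks are partitioned into $r$ sets. After deleting the chords we have two blocks, $a_1=(1,1)$, $n_1=p_0+p_1$, and $\gamma=(g+1,-g)$ with $g\geq0$. If $g=0$, then $p_1=1$ and we get (2).

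Let $g\geq1$. The map $(s_0,s_1)\mapsto gs_0+(g+1)s_1$ identifies $\Z^2/\Lambda'$ with $\Z/J$, where
$$
J=gp_0+(g+1)p_1\geq3,
$$
and it sends the box into $[0,J]$. By (C) it takes the value $1$ on the box, so $g=1$. Then $p_0$ is $3$ or $1$, and the formula for $d$ gives (3) or (4).

\emph{Type 2 with even parameter $k>0$.} The Wu set consists of all the $v_j$ and the vertices $u_1,u_3,\dots,u_{k-1}$ of the even chain. By (W), every $v_j$ belongs to a chord. One block of size $k$ remains, and $|\gamma_0|\leq k+1$ by (C). So $d=(\gamma_0^2-1)/k$ is $0$ or $k\pm2$, giving (1) or (5).

\emph{Type 2 with even parameter $-n\le-4$.} The Wu set consists of the $v_j$ of odd weight. So the $r+1$ blocks are partitioned into $r-1$ sets, each with an odd number of blocks. After deleting the chords we have three blocks, a vector $(1,1,1)$ of norm $n'=p_0+p_1+p_2$, and a vector $x$ with
$$
\textstyle\sum\gamma_i=1,\qquad\sum\gamma_ix_i=1,\qquad\sum p_ix_i=0,\qquad\sum p_ix_i^2=n .
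$$
Modulo $2$ these force $\gamma\equiv(1,0,0)$ and $x\equiv(1,1,0)$, after renumbering.

Suppose $\gamma_1\gamma_2\neq0$. For $i=1,2$ the number $\gamma_i^2-1$ is then a positive multiple of $p_i$, so $H=\sum\gamma_i^2/p_i>2+1/p_1$. By (C) there are odd $c,m,m'$ such that $\xi_i=c\gamma_i-mp_ix_i-m'p_i$ satisfies $|\xi_i|\leq p_i+1$. Since $\xi_0$ and $\xi_2$ are odd, $\sum\xi_i^2/p_i\leq n'+2+1/p_1$. This contradicts
$$
\sum\frac{\xi_i^2}{p_i}=(H-2)c^2+(c-m)^2+(c-m')^2+(n-1)m^2+(n'-1)m'^2\geq H+n' .
$$

So, renumbering again, $\gamma=(g+1,-g,0)$ with $g\geq0$, and $p_2=1$. Modulo $\gamma$ the box maps into $[0,J]\times[0,1]$, with $J=gp_0+(g+1)p_1$, and $(J,1)$ lies in the image of $\Lambda'$. Thus (C) bounds the index of $\Lambda'$:
$$
|gp_0x_0+(g+1)p_1x_1+J(p_0x_0+p_1x_1)|\leq2J+1 .
$$
If $g\geq1$, then $(g+1)x_0-gx_1=1$ gives $x_0x_1\geq0$. The bound then forces $p_0|x_0|+p_1|x_1|=1$, so that $n=2$, which is excluded.

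Hence $g=0$, $p_1=1$, $x_0=1$, and the core is $(p_0,-p_0-2,-n)$. If $p_0\geq3$ this contradicts Theorem~\ref{t:LS}. If $p_0=1$, then $x_1+x_2=-1$ and $|x_1-x_2|\leq3$. So $n=6$, which is (6).
\end{proof}

\subsection{Chords do not cross.}
In both proofs we assume that two chords cross, and use the notation of Section~\ref{ss:group}. A cocycle $u$ of $\Gamma$ with values in a character $\psi$ is the same as an affine action $z\mapsto\psi z+u$ on $\C$. For $\psi=\alpha\beta$ each $w_i$ acts as a non-trivial rotation, whose center we call $y_i$.

\begin{prop}\label{p:cross1}
In Type~1 no two chords cross.
\end{prop}
\begin{proof}
The knot runs twice around the diagram. In $\widehat\Gamma$, each passage through the $i$th of the four columns contributes $x_i^{-1}$ to the longitude, which is therefore $c^{-2}$. The longitude bounds a disk in $W$, so $c^2$ is trivial in $\pi$. Let $\mathcal R$ be the set of representations with $\rho(c)^2=1$, and take
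$$
\rho_0=\alpha\beta\oplus1\oplus\alpha^{-1}\beta,\qquad V=\C_{12}^2\oplus\C_{23}^2\oplus\C_{13}.
$$
Near $\rho_0$, the elements of $\mathcal R$ are the representations of $\Gamma'=\Gamma/\langle\!\langle c\rangle\!\rangle$.

For an $\alpha\beta$-cocycle of $\Gamma'$, the relations \eqref{e:c} with $c=1$ are equivalent to
$$
y_1+y_3=y_2+y_4,\qquad(1-a)(1+b)(y_1-y_3)+(1+a)(1-b)(y_2-y_4)=0 .
$$
So these cocycles form a plane. It contains the cocycle $u$ with $y_1=-y_3=\frac{1+a}{1-a}$ and $y_2=-y_4=-\frac{1+b}{1-b}$. Replacing $b$ by $b^{-1}$ gives the plane of $\alpha\beta^{-1}$-cocycles and an element $u'$ of it. The $\alpha^2$-cocycles form a line, and there are no untwisted cocycles. Thus the space of $\fu$-valued cocycles of $\Gamma'$ is isomorphic to $V$.

Let $f$ be the orthogonal projection onto this space. Then $\rho_0$ is an isolated zero, and Proposition~\ref{p:flat}(a) shows that every cocycle is a limit direction of representations. In particular $u\cup u'=0$ in $H^2(\Gamma';\alpha^2)$. This means that $u,u'$ are the superdiagonal entries of an upper triangular representation of $\Gamma'$. In it,
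$$
w_1=\begin{pmatrix}a&1+a&*\\0&1&1+a^{-1}\\0&0&a^{-1}\end{pmatrix},\qquad
w_2=\begin{pmatrix}b&-1-b&\frac{(1+b)^2}{1-b}\\0&1&-1-b\\0&0&b\end{pmatrix},
$$
while $w_3^{-1}=Jw_1J+\delta E_{13}$ and $w_4^{-1}=Jw_2J$, for $J=\mathrm{diag}(1,-1,1)$ and some $\delta$. Here the corner entries of $w_2$ and $w_4$ are forced, because these matrices have finite order.

The $(1,3)$ entries of $w_1w_2=w_4^{-1}w_3^{-1}$ and $w_2w_1=w_3^{-1}w_4^{-1}$ say that $(w_1w_2-w_2w_1)_{13}$ equals both $b\delta$ and $-b\delta$. So it vanishes. But it equals $2b(a-a^{-1})(1+b)/(1-b)\neq0$.
\end{proof}

\begin{prop}\label{p:cross23}
In Types~2 and~3 no two chords cross.
\end{prop}
\begin{proof}
We first construct a sphere, using a variant of Tits's extension of a Coxeter group \cite{Ti}. Identify $\Z[\widehat\Gamma/\langle r_0\rangle]$ with $\Z[\Gamma]$, and map the knot group to $\Z[\Gamma]\rtimes\widehat\Gamma$ as follows. Send $h$ to the identity, and send each $\mu_j$ with image $r_i\in\widehat\Gamma$ to $(c_i^{-1},r_i)$. Here $i$ runs from $0$ to $4$, starting and ending at the even column.

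With $h=1$, the relation of an odd column is a braid relation. For the $i$th of our four columns, the first component of either side is the sum of the orbit of $c_{i-1}^{-1}$ under $\langle x_i\rangle$, so the relation holds. For the other odd columns it is trivial. For the even column it holds because $(1,r_0)$ and $(c^{-1},r_0)$ commute. Let $\theta$ be the first component of this homomorphism. It is a cocycle with $\theta(\mu_0^2)=2$.

The knot crosses the odd columns from left to right, turns in the even column $k$, comes back, and turns again. The two passages through the $i$th of the four columns, with parameter $p'$, together contribute the $p'$th power of the product of its two top meridians. Transported to the base point, this is $2\sgn(p')N_i\in\Z[\Gamma]$, where $N_i$ is the sum of the elements of $\langle w_i\rangle$. Up to powers of the meridian, the other odd columns contribute nothing, and the two turns contribute $\pm\frac k2(c-1)$ and $\pm\frac k2(c^{-1}-1)$, with the same sign. The value of $\theta$ on the longitude has augmentation zero, so it is
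$$
L=2\sgn(p)(N_1-N_3)+2\sgn(q)(N_2-N_4)\pm\tfrac k2(c+c^{-1}-2).
$$

On the complement of the branch knot in $Y$, the cocycle $\theta$ is dual to a 2-chain with $\Z[\Gamma]$ coefficients. Its boundary in $Y$ is twice the branch knot. Capping it with two copies of the branch disk gives a class in $H_2(Z^*;\Z[\pi])=\pi_2(Z^*)$. A push-off of the disk is disjoint from the disk and has the longitude as its boundary. So this class has self-intersection $\pm2L$.

Replacing $\beta$ by $\beta^{-1}$ if necessary, assume $ab\neq1$. Let $\mathcal R$ consist of all representations of $\Gamma$, and take
$$
\rho_0=\alpha\oplus\beta^{-1}\oplus1,\qquad V=\C_{12}^2\oplus\C_{13}\oplus\C_{23}.
$$
The cocycles form $\C_{12}^3\oplus\C_{13}\oplus\C_{23}$, and $H^1(\Gamma;\fu)=H^1(\Gamma;\alpha\beta)\cong\C^2$. By Poincar\'e duality there is an $\alpha\beta$-cocycle $u_0$ with $u_0\cup\bar u_0\neq0$. Let $f$ be the orthogonal projection onto the cocycles orthogonal to $\C u_0$. No multiple of $u_0$ is a limit direction, so $\rho_0$ is an isolated zero.

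Choose a small $y$ which is not a value of $f$ on the $6$-dimensional orbit of $\rho_0$. After a conjugation depending continuously on $\rho$, each $\rho\in\mathcal R_y$ has coordinates $u+O(|u|^2)$, where $u\neq0$ is an $\alpha\beta$-cocycle orthogonal to the coboundaries. Since $\mathrm{Ad}\rho_0(L)=0$, we have $\mathrm{Ad}\rho(L)=L_u+O(|u|^2)$, with $L_u$ symmetric and linear in $u$. The operator $L_u$ interchanges $\C_{12}\oplus\C_{13}$ with the sum of $\C_{23}$ and the diagonal matrices.

Its components $\R\cdot\mathrm{diag}(0,i,0)\to\C_{12}$ and $\C_{23}\to\C_{13}$ are given by the corner entries of $L$ in the representation $\left(\begin{smallmatrix}\alpha\beta&u\\0&1\end{smallmatrix}\right)$ and in its tensor product with $\beta^{-1}$. In both, $c+c^{-1}-2$ acts as zero, and $N_i$ is the order of $w_i$ times the projection onto its fixed line. So the two entries are
$$
2p(y_1-y_3)+2q(y_2-y_4)\qquad\text{and}\qquad 2p(y_1-y_3)-2q(y_2-y_4).
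$$
Suppose both vanish. Then $w_3=w_1^{-1}$ and $w_4=w_2^{-1}$ as affine maps. By \eqref{e:c}, the translation $c=w_2^{-1}w_1^{-1}w_2w_1$ commutes with the non-trivial rotation $w_2w_1$. Hence $c=1$, all the $y_i$ coincide, and $u$ is a coboundary, which it is not.

So if $\xi_0$ is the sum of $\mathrm{diag}(0,i,0)$ and a non-zero vector of $\C_{23}$, then $|L_u\xi_0|/|u|$ is bounded below. The vectors $\xi=\xi_0\pm L_u\xi_0/|u|$ satisfy
$$
\langle\mathrm{Ad}\rho(L)\xi,\xi\rangle=\pm2|L_u\xi_0|^2/|u|+O(|u|^2).
$$
For small $y$, one of the two signs contradicts Proposition~\ref{p:flat}(b).
\end{proof}

\subsection{Chords do not split the core.}
The cores (1) and (5), and (7) with $p=1$, have at most one non-unitary entry and cannot be split.

\begin{prop}\label{p:split23}
In Types~2 and~3 no chord splits the core.
\end{prop}
\begin{proof}
Suppose a chord $q,-q$ does, and let $\ell$ be a prime factor of $q$. A power of order $\ell$ of its character gives a dihedral representation $\rho$ of the knot group in $O(2)$. It sends $h$ to $1$, the $\mu_i$ on one side to a reflection, and those on the other side to a second reflection. Choose the power so that the squared sine of the angle between the two axes is
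$$
\sigma=\cos^2(\pi/2\ell)\geq3/4 .
$$

Twist $\rho$ by sending each meridian to $s$, and put $t=s^2$. The character extends over $W$ with order a power of $\ell$. So $\rho$ extends over the disk exterior, with entries in a real cyclotomic field $\mathbb K$ of odd degree over $\Q(\sigma)$. The disk exterior is acyclic over $\mathbb K(s)$ by \cite{CG2}. Its torsion is a function of $t$, up to a unit, because changing the sign of $s$ gives a conjugate representation. As $\rho$ is self-dual, the duality argument of \cite[Theorem~6.2]{KL} shows that the torsion of the knot exterior is $\pm s^j(1-t)g(t)g(t^{-1})$ for some $g\in\mathbb K(t)$.

\emph{Computing the torsion.} In any representation with $h=1$, Fox calculus applied to \eqref{e:pres} gives
$$
G_i:=\frac{\partial W_i}{\partial\mu_i}(1-\mu_i)=-\frac{\partial W_i}{\partial\mu_{i-1}}(1-\mu_{i-1}).
$$
Row reduction of the Fox matrix then shows that the torsion is
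\begin{equation}\label{e:torsion}
\prod_i\det G_i\cdot\det\Big(\sum_iG_i^{-1}\Big)\Big/\det(1-\mu_0)^n .
\end{equation}
Suppose both top meridians of a column $p$ act as the scalar $-e^{2ix}$. For a parallel column one finds $-2G^{-1}=f_p(x)\pm i\tan x$, the sign depending on its direction, where
$$
f_p(x)=\tan x\cot px .
$$
For the even column in Type~2 one finds $-2G^{-1}=f_p(x)$, where instead $f_p(x)=1/(p\cos^2x)$.

By inserting columns $1,-1$ and flyping, we can arrange that each side has an even number of parallel columns. The terms $\pm i\tan x$ then cancel on each side. Moreover the words $W_i$ of the two columns of our chord agree after exchanging their variables, so their matrices are $G$ and $-G$.

Let $A$ and $B$ be the sums of the $f_p$ over the two sides, with $A$ containing the even column, and let $S=A+B$. By Proposition~\ref{p:cross23} the other chords cancel in $A$ and in $B$. The meridians have eigenvalues $\pm s$. Put $s=-e^{2ix}$, and write $A^*(x)=A(x+\pi/2)$, and so on. The determinant of $-2\sum G_i^{-1}$ is $SS^*(1+\sigma R)$, where
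$$
R=\frac{(A-A^*)(B-B^*)}{SS^*}.
$$

Delete the chord from $K$, and let $\Delta$ be the Alexander polynomial of the resulting knot. Comparing \eqref{e:torsion} with the same formula for $\Delta$, the torsion is $(\det G)^2\Delta(s)\Delta(-s)(1+\sigma R)/(1-t)^3$, up to a unit. Now $\det G$ is a reciprocal function of $t$, being the torsion of the $(2,q)$ torus knot up to powers of $1-t$. Also $\Delta$ satisfies the Fox--Milnor condition, since its knot has a ribbon mutant. As $R$ is even in $x$ and $R(\pi/4)=0$, we conclude that
\begin{equation}\label{e:norm}
1+\sigma R=g(t)g(t^{-1})\qquad\text{for some }g\in\mathbb K(t).
\end{equation}

This has two consequences. First, $R(x)\geq-1/\sigma\geq-4/3$ for all real $x$. Second, $1+\sigma R(0)$ is a square in $\mathbb K$, hence in $\Q(\sigma)$. Since $A^*$ has a pole at $0$,
$$
R(0)=\frac1e\sum_{p\text{ on side }B}\Big(p-\frac1p\Big).
$$
If $R(0)$ is $16$ times a quotient of odd integers, the norm of $1+\sigma R(0)$ is $5$ modulo $8$, because $4\sigma$ is an algebraic integer of trace $\ell$. So it suffices either to see that $R(0)$ has this form, or to find a value $R(x)<-4/3$. In the computations we use $f_p^*=1/f_p$ for odd $p$, and $f_p^*=-\cot x\cot px$ for a parallel even column.

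\emph{Core} (6). Here $R(0)=-16/3$.

\emph{Core} (2). If $p$ is even, $R(0)=-p^2(p+2)$. If $p$ is odd and $k=p+1\ge4$, then
$$
R=\frac{4\sin2kx\,\sin kx\,\sin(k-2)x}{\sin^32x},
$$
which is at most $-4$ at $x=2\pi/3k$.

\emph{Core} (4). If $p=2$, then $R(0)=-16/25$. If $p\geq3$, take $x=2\pi/(2p+1)$, so that $c=\cos x>3/5$. Then
$$
R=-\frac{1+2c}{4c(1-c)(2-c^2)}<-\frac43 .
$$

\emph{Core} (3) \emph{with $p\geq2$.} Let $o$ and $k$ be the odd and the even number among $p$ and $-p-3$. One of $3,o,k$ is separated from the other two.
\begin{itemize}
\item It is $3$. For $p=2,3$ we have $R(0)=80/49,\,16/9$. For $p\geq4$ take $x=2\pi/(2p+3)\leq2\pi/11$. Then
$$
R=-\frac{2\cos2x\,(1-\cos2x+2\cos3x)}{(1-\cos x)(\sin^2x+\cos^22x)}<-\frac{2\cdot0.41\cdot0.29}{0.16\cdot1}<-\frac43 .
$$
\item It is $k$. For $o=3$ we have $R(\pi/3)=-16/3$. Otherwise take $x=\pi/2|o|\leq\pi/10$, a pole of $f_o^*$. Since $\sin2x$ and $2\tan x$ are less than $\sin3x$,
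$$
R=-\frac{4\sin^23x}{\sin2x\,(\sin6x+2\tan x)}<-\frac43 .
$$
\item It is $o$. The case $o=3$ was treated above. For $o=-5$ we have $R(0)=-144/49$, and for $o=5$ we have $R(\pi/9)=-1.66\ldots$ For $|o|\geq7$, one of the points $x=\frac\pi4(1\pm\frac1{o})$ is a pole of $f_o^*$. There $\sin6x<-3/4$ and $3/4<\tan x<4/3$, so
$$
R=-\frac{2\tan x}{2\tan x+\sin6x}<-\frac43 .
$$
\end{itemize}

\emph{Core} (3) \emph{with $p=1$.} With $w=t+2+t^{-1}=4\cos^22x$, we have
$$
R=\frac{4w(w-2)}{1+2w+5w^2-w^3}.
$$
At $w=1/3$ this is $-60/59$, which is less than $-1/\sigma$ for $\ell\geq13$. For $\ell=5,7,11$, the norms of $25(1+\sigma R(0))=25+32\sigma$ are $1945$, $76609$ and $118773073$, none of which is a square.

For $\ell=3$, reduce \eqref{e:norm} at a prime of $\mathbb K$ over $2$, using Gauss's lemma. The left side becomes $(w^3+1)/(w^3+w^2+1)$, in which $t^2+t+1$ has multiplicity one. The residue field has odd degree, so this reciprocal polynomial is irreducible and has even multiplicity on the right side. This is the last contradiction needed.
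\end{proof}

For the last step we apply Donaldson's theorem to a cyclic cover, an idea used in other settings in \cite{FHMT,AKPR}.

\begin{prop}\label{p:split1}
In Type~1, if $D$ is homotopically ribbon, no chord splits the core.
\end{prop}
\begin{proof}
Suppose a chord $q,-q$ splits the core, which is then (8), or (7) with $p\geq3$.

\emph{The cover.} Collapse the two legs of the chord in $C$. Its character defines a $q$-fold cyclic cover $\widetilde C=\widetilde X\cup-\widetilde W$, which is a smooth manifold. The generator $g$ of the deck group has two fixed points, and $\widetilde X$ is a star-shaped plumbing with $q$ copies of every other leg. The involution of $W$ extends over $X$ by complex conjugation, reversing every sphere. It lifts to an involution $\tau$ with $\tau g\tau=g^{-1}$.

Put $\zeta=e^{2\pi i/q}$. The manifold $\partial\widetilde X$ is obtained from $\C P^1\times S^1$, with
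$$
g(z,w)=(\zeta z,\zeta^{\pm1}w),\qquad\tau(z,w)=(\bar z,\bar w),
$$
by regluing solid tori $V_x$ over certain marked points $x$. Each parameter outside the chord, unitary or not, gives a marked point on the real axis, together with its translates under $g$. The real point is positive or negative according to the side. Write $p_x$ for the parameter at $x$. Then $p_x$ times a horizontal circle of $\partial V_x$ is homologous in $V_x$ to the suitably oriented fiber.

The fixed set of $\tau$ in $\widetilde W$ is a lift $\widetilde D$ of $D$, disjoint from its translates. Since $K$ has Type~1, the boundary $\widetilde K$ of this disk runs along $\R P^1\times\{1\}$ and $\R P^1\times\{-1\}$ in the same direction.

\emph{The lattice.} By hypothesis $\pi_1(Y)\to\pi_1(W)$ is onto, so $\widetilde C$ is simply connected. The Euler characteristic gives $b_2(\widetilde C)=q(N-q)$. The two fixed points are mirror images and cancel in the $G$-signature theorem, so $\widetilde C$ is negative definite. By Donaldson's theorem its form, whose sign we again change, is standard.

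By the Lefschetz formula the non-trivial powers of $g$ have trace zero. As $q$ is odd, $g$ therefore permutes an orthonormal basis freely. Projection to the quotient identifies the orbits with the basis vectors of $\Z^N$ outside the block of the chord. The involution $-\tau$ acts on each orbit as a reflection, with a single fixed element. These elements define an isometric section $\iota\colon\Z^{N-q}\to H_2(\widetilde C)$.

Let $v$ be a vertex of a remaining leg, and $\tilde v$ its lift over the real axis. Then $\tilde v$ is fixed by $-\tau$, projects to $v$, and has the same norm as $v$. So on the image of $\iota$ its entries agree modulo $2$ with those of $v$. If $v$ has entries $0,\pm1$, the equality of norms forces $\tilde v=\iota(v)$.

The only other case is the vertex $v_1$ of core (7). Let $\mathbf b$ be the sum of the basis vectors in the block of $p$. The vector $\tilde v_1$ is constant on each lift of this block and has norm $p+4<3p$. So $\tilde v_1\cdot\iota(\mathbf b)=-p$, and $\tilde v_1\cdot g^j\iota(\mathbf b)=0$ for $j\neq0$.

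\emph{A homology class.} Put $\epsilon(x)=\sgn\operatorname{Im}x$ and $\epsilon_j=\epsilon(\zeta^j)$. Let $Q_x$ be the sum of the two horizontal circles of $\partial V_x$ at heights $\pm1$. Let $\Sigma$ be the chain (upper hemisphere $-$ lower hemisphere)$\,\times\{\pm1\}$, with the $V_x$ removed. Then
$$
\partial\Sigma=2\widetilde K-\sum_x\epsilon(x)Q_x+(\text{$\tau$-invariant cycles in the $V_x$ with $x$ real}).
$$
The last cycles bound in $V_x$, since $\tau$ acts as $-1$ on $H_1(V_x)=\Z$. Capping the other terms with $2\widetilde D$ and with disks in $\widetilde X$, we obtain a class $\kappa\in H_2(\widetilde C)$ such that
\begin{equation}\label{e:kappa}
\kappa\cdot u=2\epsilon(x)\,\tilde v_c\cdot u\qquad\text{for every vertex $u$ of the leg over $x$}.
\end{equation}
Here $\tilde v_c$ is the central vertex of $\widetilde X$.

For core (8), the class $g(\tilde v_1+\tilde v_2+\tilde v_3)$ is divisible by $3$, by Proposition~\ref{p:core1}. Its product with $\kappa$ is $2(\pm1\pm1\pm1)$, where the signs record the sides. So the three signs agree, a contradiction.

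\emph{Linking numbers.} For core (7) we need to know more about $\kappa$. For $j\neq0$ the knot $K'=g^j\widetilde K$ misses $\Sigma$ and the $V_x$ with $x$ real. Hence
$$
2\lk(\widetilde K,K')=\sum_x\epsilon(x)\lk(Q_x,K').
$$
The involution $g^j\tau g^{-j}$ fixes $K'$ and preserves linking numbers. If $x\in\zeta^j\R$, it takes $Q_x$ to a cycle isotopic to $-Q_x$ away from $K'$, so $\lk(Q_x,K')=0$. The linking number of a regular fiber with $K'$ jumps by $2$ across $\zeta^j\R$ and changes sign under reflection in that line. So over a point $x$ off the line it is $\pm\epsilon(\zeta^{-j}x)$. Therefore, with a sign independent of $j$,
\begin{equation}\label{e:lk}
\lk(\widetilde K,g^j\widetilde K)=\pm\sum_x\frac{\epsilon(x)\epsilon(\zeta^{-j}x)}{p_x}=\pm e\sum_i\epsilon_i\epsilon_{i-j},\qquad e=\frac{(p+2)^2}{p(p+4)}.
\end{equation}

Put $b=p\tilde v_1+(p+4)\iota(\mathbf b)$. The vectors $g^jb$ have norm $4p(p+4)$, form an orthogonal basis of the rational complement of the legs, and all have the same non-zero product with $\tilde v_c$. Let $k_j=\kappa\cdot g^jb$, with mean $\bar k$. The projection of $\kappa$ to $H_2(\widetilde X)^\perp$ is then
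$$
\kappa'=\frac1{4p(p+4)}\sum_j(k_j-\bar k)\,g^jb .
$$
This is the rational class in $\widetilde W$ determined by $2\widetilde D$. So $\tau\kappa'=\kappa'$, and $\kappa'\cdot g^j\kappa'=\pm4\lk(\widetilde K,g^j\widetilde K)$ for $j\neq0$. Thus $\kappa'\cdot g^j\kappa'=\pm4e\sum_i\epsilon_i\epsilon_{i-j}$ by \eqref{e:lk}. This also holds for $j=0$, because both sides sum to zero over $j$.

Put $\hat k=\sum k_j\zeta^j$ and $\hat\epsilon=\sum\epsilon_j\zeta^j$. Taking Fourier transforms gives $|\hat k|=4(p+2)|\hat\epsilon|$. Both numbers are purely imaginary, since $\tau\kappa'=\kappa'$ and $\tau b=-b$. Hence $\hat k=\pm4(p+2)\hat\epsilon$.

On the other hand, $p$ and $-p-4$ lie on different sides, so \eqref{e:kappa} gives
$$
k_j\equiv\pm2\epsilon_j\big((p+4)-p\big)=\pm8\epsilon_j\pmod{p(p+4)}.
$$
The number $\hat\epsilon=i\cot(\pi/2q)$ is a unit times $1-\zeta$, so it is not divisible in $\Z[\zeta]$ by any integer greater than $1$. It follows that $p+2\equiv\pm2$ modulo $p(p+4)$, which is false for $p\geq3$.
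\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:fibered}]
Let $K$ be slice. By Propositions~\ref{p:core1} and~\ref{p:core23},its core is one of (1)--(8). By Propositions~\ref{p:cross1} and~\ref{p:cross23}, no two chords cross. Suppose that the disk is homotopically ribbon, or that $K$ is outside the two undecided families. Then no chord splits the core, by Propositions~\ref{p:split23} and~\ref{p:split1}.

So every chord has a side containing no non-unitary parameter of the core. A smallest such side contains no other chord, so the two columns of its chord are neighbours. Deleting them and repeating, we reduce $K$ to its core. Proposition~\ref{p:disks} gives the converse, and the theorem follows.

By Theorem~\ref{t:Gabai}, a fibered knot of Type~1 has no pair $q,-q$, so it is outside the undecided families. The same theorem excludes non-trivial knots with core (4), (6), (7), or (1) with $k$ odd, and those with core (5) and a unitary parameter. For the remaining cores it gives conditions (a)--(d) of the corollary.
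\end{proof}

\end{document}
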